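\documentclass[twoside,reqno,12pt]{amsart}
\usepackage{amssymb,a4,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Stability for the fractional anisotropic Calder\'on problem]{Logarithmic stability for the fractional anisotropic Calder\'on problem on closed Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local source--to--solution map of the fractional Laplacian, known with error $\eps$ on an arbitrarily small ball, determines a closed Riemannian manifold of bounded geometry with error $C|\log\eps|^{-\gamma}$. A modulus of this type is the best possible. We obtain the same estimate for Gel'fand's inverse interior spectral problem, improving the known doubly logarithmic one. The main new tool is a logarithmic unique continuation estimate for the wave equation which holds up to the optimal time.
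\end{abstract}

\maketitle

\section{Introduction and statement of results}

In its geometric form, the anisotropic Calder\'on problem asks whether a compact Riemannian manifold with boundary is determined by the boundary values and normal derivatives of its harmonic functions. The answer is positive for surfaces, modulo conformal changes, and for real analytic manifolds \cite{LaU}. Uniqueness for smooth metrics in dimensions $n\ge3$ has recently been announced in \cite{OAI}. For the fractional version of the problem on a closed manifold, uniqueness was proved by Feizmohammadi, Ghosh, Krupchyk and Uhlmann \cite{FGKU}.

The goal of this paper is to make the theorem of \cite{FGKU} quantitative, with the optimal type of modulus of continuity. Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$, let $P_g=-\Delta_g$, and let $\alpha\in(0,1)$. All functions are real valued. For an open set $\cO\subset M$, the local source--to--solution map is
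\[
L_{M,g,\cO}f=(P_g^{-\alpha}f)|_{\cO},\qquad f\in C_0^\infty(\cO),\quad (f,1)_{L^2(M)}=0,
\]
where $P_g^{-\alpha}$ is defined by the spectral theorem on functions of mean zero.

A stability estimate requires a priori bounds. For $\Lambda\ge1$, let $\cM(n,\Lambda)$ be the class of manifolds as above with
\[
\operatorname{diam}M\le\Lambda,\qquad \operatorname{inj}M\ge\Lambda^{-1},\qquad |\nabla^k\mathrm{Rm}|\le\Lambda,\quad k=0,1,2.
\]
Nothing is assumed about topology, trapped geodesics or conjugate points. Our main theorem is the following.

\begin{thm}\label{thm_main}
Let $\alpha\in(0,1)$ and $0<r_0<\Lambda^{-1}$. There are $C,\gamma>0$, depending only on $n,\Lambda,r_0$, and $\eps_0>0$, depending also on $\alpha$, with the following property. Let $(M_1,g_1),(M_2,g_2)\in\cM(n,\Lambda)$ have a common open subset $\cO$ on which $g_1=g_2$, and let $\cO$ contain the ball $B(p_0,r_0)$ of each manifold. Assume that $0<\eps\le\eps_0$ and
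\begin{equation}\label{eq_data}
\|L_{M_1,g_1,\cO}f-L_{M_2,g_2,\cO}f\|_{L^2(\cO)}\le\eps\|f\|_{L^2(\cO)}
\end{equation}
for all $f\in C_0^\infty(\cO)$ of mean zero. Then there is a diffeomorphism $\Phi:M_1\to M_2$ such that
\begin{equation}\label{eq_main}
\|\Phi^*g_2-g_1\|_{L^\infty(M_1,g_1)}\le C|\log\eps|^{-\gamma}.
\end{equation}
\end{thm}

In particular, the Gromov--Hausdorff distance $d_{GH}(M_1,M_2)$ is $O(|\log\eps|^{-\gamma})$. Apart from the value of $\gamma$, this cannot be improved.

\begin{thm}\label{thm_sharp}
Let $n\ge2$ and $\alpha\in(0,1)$. There are $\Lambda,r_0,c>0$ and a sequence $\eps_k\to0$ such that, for each $k$, some pair of metrics on the $n$-torus satisfies the hypotheses of Theorem \ref{thm_main} with $\eps=\eps_k$, while
\[
d_{GH}(M_1,M_2)\ge c|\log\eps_k|^{-5(2n+1)}.
\]
\end{thm}

\begin{rem}
Theorem \ref{thm_main} contains \cite[Theorem 1.1]{FGKU}. Indeed, any two closed connected $n$-manifolds lie in a common class $\cM(n,\Lambda)$. If their data agree, letting $\eps\to0$ gives $d_{GH}(M_1,M_2)=0$, so they are isometric.
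\end{rem}

The result of \cite{FGKU}, which followed the Gevrey case \cite{Fei}, has been extended to complete manifolds \cite{CO}, to exterior data \cite{FGKRSU}, and to an unknown metric on $\cO$ \cite{CR}. An additional unknown potential is recovered in \cite{FKU1} under geometric assumptions, and in \cite{FKU2} without them. The global results in these works concern exact data. For the recovery of a potential in a known Euclidean background, logarithmic stability and its optimality are due to R\"uland and Salo \cite{RS1,RS2}. The work closest to Theorem \ref{thm_main} is that of Baers and R\"uland \cite{BR}. They show that $L_{M,g,\cO}$ stably determines the corresponding map for $\alpha=1$, which gives stability whenever the local problem is stable. To our knowledge, Theorem \ref{thm_main} is the first stability estimate for the fractional problem on general closed manifolds. We keep the setting of \cite{FGKU} and do not treat potentials.

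Our method also applies to heat and spectral data. Given balls of the same radius, less than $\Lambda^{-1}$, in $M_1$ and $M_2$, we identify them using normal coordinates. We call the resulting set $\cB$ an \emph{$\eps$-common ball} if $(1+\eps)^{-1}g_1\le g_2\le(1+\eps)g_1$ on $\cB$. Norms on $\cB$ are taken with respect to $g_1$, and we write $P_j=P_{g_j}$.

\begin{thm}\label{thm_heat}
Let $M_1,M_2\in\cM(n,\Lambda)$ have an $\eps$-common ball $\cB$ of radius $r_0$, and assume that
\begin{equation}\label{eq_heat}
\|e^{-tP_1}f-e^{-tP_2}f\|_{L^2(\cB)}\le\eps\|f\|_{L^2(\cB)},\qquad f\in C_0^\infty(\cB),\quad 1\le t\le2.
\end{equation}
If $0<\eps\le\eps_0$, then \eqref{eq_main} holds for some diffeomorphism $\Phi$. Here $C,\gamma,\eps_0>0$ depend only on $n,\Lambda,r_0$.
\end{thm}

\begin{rem}
Bosi, Kurylev and Lassas \cite[Theorem 1]{BKL} proved that $\eps$-close interior spectral data give $d_{GH}\le C(\log|\log\eps|)^{-\gamma}$, and left open whether this modulus is optimal. Theorem \ref{thm_heat} removes one logarithm, although we do not track base points. Indeed, the smooth manifolds of their class have uniformly $C^4$ metrics in harmonic coordinates, so they lie in some $\cM(n,\Lambda)$. In \cite[Definition 3]{BKL} the balls are $\eps$-common, and the eigenvalues below $1/\eps$ are grouped in intervals of length less than $\eps$. The restricted eigenfunctions of each group agree within $\eps$ in $L^2$, up to a unitary matrix. Hence the restricted spectral projections of each interval differ by $O(\eps)$. Since $\operatorname{Tr}e^{-P_j}\le C$, summing gives \eqref{eq_heat} with $C\eps$ in place of $\eps$.
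\end{rem}

We next explain the structure of the proof. As in \cite{FGKU}, we turn the fractional data into a moment problem and pass to the wave equation. In this way Theorems \ref{thm_main} and \ref{thm_heat} are reduced to the following statement, with $\sigma=|\log\eps|^{-1/3}$.

\begin{thm}\label{thm_wave}
Let $M_1,M_2\in\cM(n,\Lambda)$ have an $e^{-1/\sigma}$-common ball $\cB$ of radius $2r$. Assume that
\begin{equation}\label{eq_wave}
\big\|e^{-sP_1}\cos(t\sqrt{P_1})f-e^{-sP_2}\cos(t\sqrt{P_2})f\big\|_{L^2(\cB)}\le e^{-1/\sigma}\|f\|_{L^2(\cB)}
\end{equation}
for $f\in C_0^\infty(\cB)$, $\sigma\le s\le1$ and $|t|\le4\Lambda$. If $0<\sigma\le\sigma_0$, then $\|\Phi^*g_2-g_1\|_{L^\infty}\le C\sigma^\gamma$ for some diffeomorphism $\Phi:M_1\to M_2$. Here $C,\gamma,\sigma_0>0$ depend only on $n,\Lambda,r$.
\end{thm}

To prove this, we recover distance functions by a variant of the boundary control method of Belishev and Kurylev \cite{BK}, and then apply a theorem of Fefferman, Ivanov, Lassas, Lu and Narayanan \cite{FILLN}. As emphasized in \cite{FO1}, the stability of that method is governed by the cost of unique continuation near the optimal time. The main new ingredient is the next estimate for this cost. For fixed $r$, put
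\[
D(p,R)=\{(t,x)\in\R\times B(p,r):\ |t|+d(p,x)<R\}.
\]

\begin{thm}\label{thm_uc}
Let $0<r\le1$. There are $N,\delta_0>0$, depending only on $n,\Lambda,r$, with the following property. Let $(M,g)\in\cM(n,\Lambda)$, $p\in M$, $0<R\le2\Lambda$ and $0<\delta\le\delta_0$. Then there is $s_*\in(0,\delta^2]$ such that for all $v\in L^2(M)$, with $u(t)=\cos(t\sqrt{P_g})v$,
\begin{equation}\label{eq_uc}
\|e^{-s_*P_g}v\|_{L^2(B(p,R-\delta))}\le e^{\delta^{-N}}\|u\|_{L^2(D(p,R))}+\delta\|v\|_{L^2(M)}.
\end{equation}
If $v\in H^1(M)$, then also
\begin{equation}\label{eq_uc2}
\|v\|_{L^2(B(p,R))}\le e^{\delta^{-N}}\|u\|_{L^2(D(p,R))}+\delta\|v\|_{H^1(M)}.
\end{equation}
\end{thm}

By finite speed of propagation, the ball in \eqref{eq_uc2} cannot be enlarged. The qualitative statement is Tataru's theorem \cite{Ta}. Logarithmic estimates on a ball smaller by a fixed margin were proved in \cite{BKL0,LL}. The known bounds for their constants grow exponentially as the margin shrinks \cite{BKL,BILL,FO2}, and this is the origin of the second logarithm.

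From Robbiano \cite{Ro} and Tataru \cite{Ta} we take the idea of combining a Carleman estimate with Gaussian smoothing in time. Sweeping by hyperboloids is also standard in the works just cited. The difference is that we do not iterate local estimates. We treat the smoothing as a heat flow, move the Carleman weight along this flow, and show that a single weighted energy is almost monotone.

Section \ref{sec_red} derives Theorems \ref{thm_main} and \ref{thm_heat} from Theorem \ref{thm_wave}. Section \ref{sec_wave} derives Theorem \ref{thm_wave} from Theorem \ref{thm_uc}, which is proved in Section \ref{sec_uc}. Theorem \ref{thm_sharp} is proved in Section \ref{sec_sharp}. Throughout, $C$ and $c$ are positive constants depending only on the fixed parameters of the theorem being proved, and $G_s(t)=(4\pi s)^{-1/2}e^{-t^2/4s}$. We often use the formula
\begin{equation}\label{eq_trans}
e^{-sP_g}\cos(t\sqrt{P_g})=\int_\R G_s(t-\xi)\cos(\xi\sqrt{P_g})\,d\xi.
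\end{equation}

\section{Proof of Theorem \ref{thm_main} and Theorem \ref{thm_heat}}\label{sec_red}

\subsection{Proof of Theorem \ref{thm_main}}
The balls of radius at most $r_0$ about $p_0$ are the same in both manifolds. Let $a=r_0/2$ and $\cB=B(p_0,a)$. Fix $f,k\in C_0^\infty(\cB)$ of unit $L^2$ norm, and set
\[
w(t)=\big(\cos(t\sqrt{P_1})f-\cos(t\sqrt{P_2})f,k\big)_{L^2(\cB)}.
\]
Then $w$ is even and $|w|\le2$. For $|t|\le a$, finite speed of propagation shows that the two waves are the same function in $C_0^\infty(\cO)$, so $w(t)=0$. For such $t$, the source $f-\cos(t\sqrt{P_j})f$ has mean zero and norm at most $2$. By \eqref{eq_data}, the function
\[
z(t)=\big((L_{M_1,g_1,\cO}-L_{M_2,g_2,\cO})(f-\cos(t\sqrt{P_j})f),k\big)_{L^2(\cB)}
\]
satisfies $|z(t)|\le2\eps$ for $|t|\le a$.

We first bound some moments of $w$. Let $q$ be an even function with $q'(\xi)=\xi^{2\alpha-2}$ for $\xi>0$. It is locally integrable, and away from the origin its Fourier transform is a nonzero multiple of $|\omega|^{-2\alpha}$. The function $K_t(\xi)=q(\xi+t)+q(\xi-t)-2q(\xi)$ is $O(|\xi|^{2\alpha-3})$ at infinity, hence integrable, and
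\[
\int_\R K_t(\xi)\cos(\xi\omega)\,d\xi=c_\alpha\,\omega^{-2\alpha}(1-\cos t\omega),\qquad \omega>0,
\]
with $c_\alpha\ne0$. By continuity, the integral vanishes at $\omega=0$. The spectral theorem therefore gives $c_\alpha z(t)=2\int_a^\infty K_t(\xi)w(\xi)\,d\xi$. Expanding $K_t$ in powers of $t$, we obtain for $|t|<a$,
\[
c_\alpha z(t)=-4\sum_{m=1}^\infty b_mI_m\,(t/a)^{2m},\qquad I_m=\int_a^\infty w(\xi)\,\xi^{2\alpha-1}(a/\xi)^{2m}\,d\xi,
\]
where
\[
b_m=\frac{(2-2\alpha)(3-2\alpha)\cdots(2m-2\alpha)}{(2m)!}\in\Big[\frac{1-\alpha}{2m^2},1\Big].
\]
As $|I_m|\le C$, the function $z$ extends holomorphically to $|t|<a$, with $|z|\le C$ for $|t|\le a/2$. The two constants theorem gives $|z|\le C\eps^\theta$ for $|t|\le a/4$, with an absolute $\theta>0$. By Cauchy's inequalities,
\begin{equation}\label{eq_mom}
|I_m|\le C^m\eps^\theta,\qquad m\ge1.
\end{equation}

Now let $0<s\le1$ and $|t|\le4\Lambda$. In view of \eqref{eq_trans}, we must estimate $J=\int_\R G_s(t-\xi)w(\xi)\,d\xi$. With $x=(a/\xi)^2$, we have
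\[
J=\int_a^\infty F(x)\,x\,\xi^{2\alpha-1}w(\xi)\,d\xi,\qquad F(x)=x^{-1}\xi^{1-2\alpha}\big(G_s(\xi-t)+G_s(\xi+t)\big).
\]
The function $F$ is holomorphic in the right half plane. If $0<x\le1$ and $|\zeta-x|\le x/2$, then $|\arg\zeta|\le\pi/6$, and so $\operatorname{Re}(a\zeta^{-1/2}\pm t)^2\ge c/x-C$. Hence $|F(\zeta)|\le e^{C/s-c/x}$, and
\[
|F^{(l)}(x)|\le l!\,(2/x)^le^{C/s-c/x}\le e^{C/s}(Cl^2)^l,\qquad l\ge1.
\]
In particular $F\in C^\infty([0,1])$. For $d\ge2l$, Jackson's theorem \cite[Chapter 4]{Ch} gives a polynomial $Q$ of degree at most $d$ with $\|F-Q\|_\infty\le(C/d)^l\|F^{(l)}\|_\infty$ on $[0,1]$, where $C$ is absolute. Taking $d$ large and $l=\lfloor c\sqrt d\rfloor$, we get $\|F-Q\|_\infty\le e^{C/s-c\sqrt d}$. The coefficients of $Q$ are bounded by $C^d\|Q\|_\infty\le C^de^{C/s}$, as one sees by expanding in Chebyshev polynomials. Thus \eqref{eq_mom} gives
\[
|J|\le e^{C/s}\big(C^d\eps^\theta+e^{-c\sqrt d}\big).
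\]
With $d=\lfloor c|\log\eps|\rfloor$, this is at most $\exp(C/s-c|\log\eps|^{1/2})$. For small $\eps$ we obtain \eqref{eq_wave} with $\sigma=|\log\eps|^{-1/3}$, and Theorem \ref{thm_wave} gives \eqref{eq_main}. \qed

\subsection{Proof of Theorem \ref{thm_heat}}
For $f,k\in C_0^\infty(\cB)$ of unit norm, let
\[
H(z)=(e^{-zP_1}f-e^{-zP_2}f,k)_{L^2(\cB)}.
\]
This function is holomorphic and bounded by $C$ for $\operatorname{Re}z>0$, and $|H|\le\eps$ on $[1,2]$. By Hopf's lemma, the harmonic measure of $[1,2]$ in the slit half plane is at least $c\operatorname{Re}z$ for $|z|\le3/2$. Hence $|H(z)|\le C\eps^{cs}$ when $|z-s|\le s/2$ and $0<s\le1$. Expanding the cosine, we see that the pairing of the difference in \eqref{eq_wave} with $k$ equals $\sum_{m\ge0}t^{2m}H^{(m)}(s)/(2m)!$. By Cauchy's inequalities, its modulus is at most $Ce^{2t^2/s}\eps^{cs}$. So \eqref{eq_wave} holds again with $\sigma=|\log\eps|^{-1/3}$, and Theorem \ref{thm_wave} applies. \qed

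\section{Proof of Theorem \ref{thm_wave}}\label{sec_wave}

Let $p_0$ be the center of $\cB$. A subscript $j$ indicates that an object refers to $M_j$. With $N$ from Theorem \ref{thm_uc}, set
\[
\delta=\sigma^{1/(N+3)},\qquad \varrho=\delta^{1/(2n+4)},\qquad \theta=\delta^{1/2}/\varrho=\varrho^{n+1},
\]
and assume that $\sigma$ is small. For $F\in L^2((-2\Lambda,2\Lambda)\times\cB)$, define
\[
W_jF=\int\cos(t\sqrt{P_j})F(t)\,dt,\qquad T_jF=e^{-\sigma P_j}W_jF.
\]
Call $F$ admissible if $\|F\|_{L^2}\le10e^{\delta^{-N}}$.

\begin{lem}\label{lem_control}
Let $p\in B(p_0,r)$, $0<R\le2\Lambda$ and $i,j\in\{1,2\}$.
\begin{itemize}
\item[(a)] If $F,F'$ are admissible and $s\in\{0,\delta\}$, then
\[
\big|(e^{-sP_1}T_1F,T_1F')_{L^2(M_1)}-(e^{-sP_2}T_2F,T_2F')_{L^2(M_2)}\big|\le\delta^2.
\]
\item[(b)] If $F\in L^2(D_i(p,R))$ is admissible, then $\|T_jF\|_{L^2(M_j\setminus B_j(p,R+\varrho))}\le\delta$.
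\item[(c)] If $k\in H^1(M_j)$ vanishes outside $B_j(p,R-\varrho)$ and $\|k\|_{L^2}\le2$, then there is $F\in L^2(D_j(p,R))$ with $\|F\|_{L^2}\le3e^{\delta^{-N}}$ and $\|T_jF-k\|_{L^2}\le3\delta\|k\|_{H^1}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We have the Blagoveshchenskii type identity
\[
(e^{-sP_j}T_jF,T_jF')=\frac12\sum_\pm\iint\big(e^{-(s+2\sigma)P_j}\cos((t\pm t')\sqrt{P_j})F(t),F'(t')\big)\,dt\,dt'.
\]
The volume densities on $\cB$ differ by $O(e^{-1/\sigma})$. By \eqref{eq_wave}, the difference in (a) is therefore at most $C\exp(2\delta^{-N}-\delta^{-N-3})\le\delta^2$.

(b) Minimizing $g_i$-geodesics from $p$ of length less than $r$ stay in $\cB$. Hence $|t|+d_j(p,x)\le R+\delta$ on $D_i(p,R)$, and $W_jF$ is supported where $d_j(p,\cdot)\le R+\delta$. The Davies--Gaffney inequality \cite{Da} states that $\|1_Xe^{-\sigma P_j}1_{X'}\|\le e^{-d_j(X,X')^2/4\sigma}$. Since $\varrho\ge2\delta$, the norm in (b) is at most $C\exp(\delta^{-N}-\delta^{-N-1}/4)\le\delta$.

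(c) This is the usual duality between observation and control, see \cite{LL}. By \eqref{eq_uc},
\[
|(e^{-s_*P_j}k,v)|\le\|k\|\big(e^{\delta^{-N}}\|\cos(t\sqrt{P_j})v\|_{L^2(D_j(p,R))}+\delta\|v\|\big),\qquad v\in L^2(M_j).
\]
The Hahn--Banach theorem gives $F\in L^2(D_j(p,R))$, with the required norm bound, such that $\|e^{-s_*P_j}k-W_jF\|\le\delta\|k\|$. Now apply $e^{-\sigma P_j}$, and use $\|k-e^{-sP_j}k\|\le\sqrt s\,\|k\|_{H^1}$ with $s=s_*+\sigma\le2\delta^2$.
\end{proof}

Fix $x\in M_1$. Let $v$ be the multiple of $(\varrho-d_1(x,\cdot))_+$ with unit $L^2$ norm, so that $\|v\|_{H^1}\le C/\varrho$. For each $p\in B(p_0,r)$, part (c) gives
\[
F_p\in L^2\big(D_1(p,d_1(p,x)+2\varrho)\big),\qquad \|T_1F_p-v\|\le C\theta.
\]
Put $F=F_{p_0}$ and $\tilde v=T_2F$. By (a), $\|\tilde v\|=1+O(\theta)$. We claim that for every $p\in B(p_0,r)$,
\begin{equation}\label{eq_annulus}
\int_{\{y\in M_2:\ |d_2(p,y)-d_1(p,x)|>4\varrho\}}\tilde v^2\,dV_{g_2}\le C\theta.
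\end{equation}

Write $d=d_1(p,x)$. Part (a), applied to $F-F_p$, gives $\|\tilde v-T_2F_p\|\le C\theta$. By (b), the norm of $\tilde v$ outside $B_2(p,d+3\varrho)$ is then $O(\theta)$.

It remains to treat $B_2(p,d-4\varrho)$ when $d>4\varrho$. By the spectral theorem and (a),
\begin{align*}
\|\tilde v-e^{-\delta P_2}\tilde v\|^2&\le((1-e^{-\delta P_2})T_2F,T_2F)\le((1-e^{-\delta P_1})T_1F,T_1F)+2\delta^2\\
&\le2\delta\|v\|_{H^1}^2+C\theta^2\le C\theta^2.
\end{align*}
Let $0\le\zeta\le1$ be a $\varrho^{-1}$-Lipschitz function equal to $1$ on $B_2(p,d-4\varrho)$ and to $0$ outside $B_2(p,d-3\varrho)$. Then $k=\zeta e^{-\delta P_2}\tilde v$ satisfies $\|k\|\le2$ and $\|k\|_{H^1}\le C\delta^{-1/2}$. By (c), there is an admissible $F'\in L^2(D_2(p,d-2\varrho))$ with $\|T_2F'-\zeta\tilde v\|\le C\theta$. Using (a), we get $\|T_1F'\|\le C$ and
\[
(\tilde v,\zeta\tilde v)=(T_2F,T_2F')+O(\theta)=(T_1F,T_1F')+O(\theta)=(v,T_1F')+O(\theta).
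\]
Since $v$ vanishes on $B_1(p,d-\varrho)$, part (b) gives $|(v,T_1F')|\le\delta$. This proves \eqref{eq_annulus}.

Choose a set $Y\subset B(p_0,r)$, containing $p_0$, which has at most $C\varrho^{-n}$ points and is $\varrho$-dense in that ball for both metrics. The sum of \eqref{eq_annulus} over $p\in Y$ is at most $C\varrho<\|\tilde v\|^2$. Hence there is $y\in M_2$ with
\[
|d_2(p,y)-d_1(p,x)|\le4\varrho\quad\text{for all }p\in Y.
\]
The same argument works with $M_1$ and $M_2$ interchanged. Thus the sets
\[
\mathcal R_Y(M_j)=\{d_j(x,\cdot)|_Y:\ x\in M_j\}\subset\ell^\infty(Y)
\]
are at Hausdorff distance at most $4\varrho$. We now use the following result.

\begin{thm}[{\cite[Theorem 1.2 and Lemma 1.1]{FILLN}}]
For $n\ge2$ and $\Lambda'\ge1$ there are $C,\eta_0>0$ with the following property. Let $M$ be a closed connected $n$-manifold with $\operatorname{diam}M\le\Lambda'$, $\operatorname{inj}M\ge1/\Lambda'$ and $|\mathrm{Sec}|\le\Lambda'^2$. Let $0<\eta<\eta_0$, and let $Y$ be a finite $\eta$-net in a ball of radius greater than $1/\Lambda'$. Let $\widehat{\mathcal R}\subset\ell^\infty(Y)$ be a finite set at Hausdorff distance less than $\eta$ from $\mathcal R_Y(M)$. Then the vectors in $\widehat{\mathcal R}$ determine a smooth Riemannian manifold $\widehat M$, and there is a diffeomorphism $\widehat M\to M$ with bi-Lipschitz constant $1+C\eta^{1/12}$.
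\end{thm}

Take $\Lambda'=2/r$ and $\eta=6\varrho$, and let $\widehat{\mathcal R}$ be a finite $\varrho$-net in $\mathcal R_Y(M_1)$. The same data serve for $M_1$ and $M_2$. Composing the two diffeomorphisms, we obtain $\Phi:M_1\to M_2$ with bi-Lipschitz constant $1+C\varrho^{1/12}$. As $\varrho$ is a fixed power of $\sigma$, Theorem \ref{thm_wave} follows. \qed

\section{Proof of Theorem \ref{thm_uc}}\label{sec_uc}

We may assume that $v$ is smooth, $\|v\|_{L^2}=1$, and $\delta$ is small. Put $\cN=\|u\|_{L^2(D(p,R))}$ and $U(s,t)=e^{-sP_g}u(t)$. Then
\begin{equation}\label{eq_U}
\p_sU=\p_t^2U=\Delta_gU.
\end{equation}
Let $\vartheta(t,x)=(R-d(p,x)-|t|)_+$. For $t\in\R$, $0<s\le1$ and $l=0,1,2$, we have
\begin{equation}\label{eq_obs}
\|e^{\vartheta^2/8s}\p_t^lU(s,t)\|_{L^2(B(p,r))}\le e^{C/s}\cN+Cs^{-1}.
\end{equation}
To see this, use \eqref{eq_trans} and $|\p_t^lG_s(t)|\le Cs^{-1}e^{-t^2/8s}G_{4s}(t)$. If $|t-\xi|<\vartheta$, then $(\xi,x)\in D(p,R)$, and the Cauchy--Schwarz inequality gives the first term. If $|t-\xi|\ge\vartheta$, the Gaussian factor cancels the weight, and $\|u(\xi)\|\le1$ gives the second.

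\subsection{A function adapted to a geodesic}
Fix $x_0\in M$ with $r\le L<R-\delta$, where $L=d(p,x_0)$. Let $\Gamma$ be a unit speed geodesic with $\Gamma(0)=p$ and $\Gamma(L)=x_0$, and let $e_2,\dots,e_n$ be a parallel orthonormal frame normal to it. Consider the Fermi map
\[
\Xi(y_1,y')=\exp_{\Gamma(y_1)}\Big(\sum_{i\ge2}y_ie_i\Big)\quad\text{on}\quad Z=\{-1<y_1<2\Lambda+1,\ |y'|<a\}.
\]
For small $a=a(n,\Lambda)>0$, it is a local diffeomorphism with at most $C$ preimages of each point. The pulled back metric, still denoted by $g$, satisfies
\begin{equation}\label{eq_fermi}
\begin{gathered}
\|g_{ij}\|_{C^2(Z)}\le C,\qquad g_{ij}=\delta_{ij}+O(|y'|^2),\\
\p g_{ij}=O(|y'|),\qquad \p_1g_{11}=O(|y'|^2).
\end{gathered}
\end{equation}
These standard facts follow from the Jacobi equation along the geodesics $\lambda\mapsto\Xi(y_1,\lambda y')$, differentiated at most twice in $y$. For the last one, let $T$ be the velocity and $J$ the variation field in $y_1$. Then $|T|=|y'|$ and $\nabla_JT=\nabla_TJ=O(|y'|^2)$. So the $y_1$-derivative of
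\[
\p_\lambda^2|J|^2=2|\nabla_TJ|^2+2g(\mathrm{Rm}(T,J)T,J)
\]
is $O(|y'|^2)$, while $|J|^2=1$ and $\p_\lambda|J|^2=0$ at $\lambda=0$.

We pull back all functions to $Z$ and define
\[
\rho(y)=R-y_1-A|y'|^2,\qquad \mu=|\nabla_g\rho|^2-1.
\]
Fix $A=A(n,\Lambda,r)$ so large that the following hold:
\begin{itemize}
\item[(i)] $\{y_1\ge0,\ \rho\ge0\}$ is compact in $Z$, and $|y'|\le r/4$ there;
\item[(ii)] $\rho\le R-d(p,\Xi(y))$ when $y_1\ge r/8$;
\item[(iii)] $|y'|^2\le\mu\le C$.
\end{itemize}
Property (ii) holds because the straight segment from $0$ to $y$ has length at most $y_1+(4/r+C)|y'|^2$. Property (iii) follows from $|\nabla_g\rho|^2=(1+4A^2|y'|^2)(1+O(|y'|^2))$.

By \eqref{eq_fermi}, the $(1,1)$ entry of $\Hess_g\rho$ is $O(|y'|^2)$, the $(1,i)$ entries are $O(|y'|)$, and the others are bounded. The $y'$-components of $\nu=\nabla_g\rho/|\nabla_g\rho|$ are $O(|y'|)$. Writing $X=X_\parallel\nu+X_\perp$ with $X_\perp\perp\nu$, and using (iii), we conclude that
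\begin{equation}\label{eq_hessrho}
|\Hess_g\rho(X,X)|\le K(\mu X_\parallel^2+|X_\perp|^2),\qquad K=K(n,\Lambda,r).
\end{equation}

\subsection{The moving weight and a Carleman estimate}
We use two parameters. First $\kappa\in(0,1)$ will be fixed, and then $h=\delta^{N_0}$ with $N_0$ large. Until then, $C$ is independent of both, while $C_\kappa$ may depend on $\kappa$ but not on $N_0$. Set
\[
s_1=h(8\Lambda/\delta)^{1/\kappa},\qquad \eta=\frac\delta8\Big(\frac h{s_1}\Big)^{1/2},\qquad \ell(s)=2\Lambda\Big(\frac hs\Big)^\kappa,\quad h\le s\le s_1.
\]
Thus $\eta$ does not depend on $h$, and $\ell$ decreases from $2\Lambda$ to $\delta/4$. We require $s_1\le\delta^3$.

On $\R\times Z$, let $\la\cdot,\cdot\ra$, $\nabla$, $\Hess$ and $\Box=\Delta_g-\p_t^2$ refer to the Lorentzian metric $g-dt^2$. Integrals and $L^2$ norms are taken with respect to $dt\,dV_g$, and $|df|^2=f_t^2+|\nabla_gf|^2$. Define
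\begin{gather*}
b=\sqrt{t^2+\ell^2},\qquad \psi=\rho-b,\qquad \phi=\frac{\psi^2}{8s},\qquad \tau=\frac{\psi}{4s},\\
m=\la\nabla\psi,\nabla\psi\ra=\mu+\frac{\ell^2}{b^2},\qquad \beta=\frac{\psi m}{b}.
\end{gather*}
We work in the compact set $\Omega_s=\{y_1\ge r/8,\ \psi\ge\eta/2\}\subset\R\times Z$. There we have
\begin{equation}\label{eq_sizes}
\begin{gathered}
\delta/4\le b\le C,\qquad c\delta^2\le m\le C,\qquad \beta\ge\delta^{C_\kappa},\qquad \delta^{C_\kappa}h^{-1}\le\tau\le Ch^{-1},\\
|\beta|+|\beta_t|+|\beta_{tt}|\le\delta^{-C},\qquad |\beta_s|+|\Box\phi|+|d\Box\phi|+|\Box\tau|\le\delta^{-C}h^{-1}.
\end{gathered}
\end{equation}

\begin{lem}\label{lem_carl}
There is $C_1=C_1(n,\Lambda,r)\ge1$ such that the following holds when $N_0$ is large enough, depending on $\kappa$. If $h\le s\le s_1$, $w$ is smooth and supported in $\Omega_s$, and $f=e^\phi w$, then
\[
\int\tau^2m^2f^2\le C_1\int\beta(f_t^2+\tau^2f^2)+\|e^\phi\Box w\|^2.
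\]
\end{lem}

\begin{proof}
Let $\zeta=\omega\p_t+X$ and $q=\la\zeta,\nabla\psi\ra$. Then $\sqrt{1+\mu}\,X_\parallel=q+b_t\omega$ and $|b_t|\le1$. Therefore $\mu X_\parallel^2\le2m(q^2+\omega^2)$, and
\[
|X_\perp|^2-\la\zeta,\zeta\ra=\omega^2-X_\parallel^2=\frac{m\omega^2-2qb_t\omega-q^2}{1+\mu}\le2m\omega^2+\frac{q^2}m.
\]
Since $\Hess\psi(\zeta,\zeta)=\Hess_g\rho(X,X)-b_{tt}\omega^2$ and $b_{tt}=\ell^2/b^3\le m/b$, the bound \eqref{eq_hessrho} gives
\begin{equation}\label{eq_hesspsi}
\Hess\psi(\zeta,\zeta)\ge-K\la\zeta,\zeta\ra-C\frac mb\,\omega^2-\frac Cm\la\zeta,\nabla\psi\ra^2.
\end{equation}
We have $\nabla\phi=\tau\nabla\psi$ and $\Hess\phi=\tau\psi^{-1}d\psi\otimes d\psi+\tau\Hess\psi$. Applying \eqref{eq_hesspsi} to $\nabla\psi$ and to $\nabla f$, we get
\begin{align}
\Hess\phi(\nabla\phi,\nabla\phi)&\ge\frac{\tau^3m^2}\psi-C\frac{\tau^3m}b,\label{eq_h1}\\
\Hess\phi(\nabla f,\nabla f)&\ge-K\tau\la\nabla f,\nabla f\ra-C\frac{\tau m}bf_t^2-\frac C{\tau m}\la\nabla f,\nabla\phi\ra^2.\label{eq_h2}
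\end{align}

Write $e^\phi\Box w=\cS f-\cA f$, where
\[
\cS f=\Box f+\tau^2mf,\qquad \cA f=2\la\nabla\phi,\nabla f\ra+(\Box\phi)f.
\]
Integration by parts gives the usual identity
\begin{align*}
\|e^\phi\Box w\|^2={}&\|\cS f\|^2+\|\cA f\|^2+2\int f\la\nabla f,\nabla\Box\phi\ra\\
&+4\int\big(\Hess\phi(\nabla f,\nabla f)+\Hess\phi(\nabla\phi,\nabla\phi)f^2\big).
\end{align*}
By \eqref{eq_sizes}, $\tau m$ is as large as we wish when $N_0$ is large. The contribution of the last term in \eqref{eq_h2} is then at most $\|\cA f\|^2+\|(\Box\phi)f\|^2$ in absolute value. With $I=\int\tau mb^{-1}(f_t^2+\tau^2f^2)$, it follows that
\begin{equation}\label{eq_c1}
\begin{aligned}
4\int\frac{\tau^3m^2}\psi f^2+\|\cS f\|^2\le{}&\|e^\phi\Box w\|^2+CI+4K\int\tau\la\nabla f,\nabla f\ra\\
&+\delta^{-C}\big(\|df\|^2+h^{-2}\|f\|^2\big).
\end{aligned}
\end{equation}
For any smooth function $\lambda$,
\[
\int\lambda\la\nabla f,\nabla f\ra=\int\Big(\lambda\tau^2m+\frac12\Box\lambda\Big)f^2-\int\lambda f\,\cS f.
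\]
We use this with $\lambda=\tau$ and $\lambda=1$, noting that $|df|^2=\la\nabla f,\nabla f\ra+2f_t^2$. By Young's inequality, the last two terms of \eqref{eq_c1} are at most
\[
CI+\|\cS f\|^2+\delta^{-C}\big(\|f_t\|^2+h^{-2}\|f\|^2\big).
\]
By \eqref{eq_sizes}, $I\ge\delta^{C_\kappa}h^{-1}(\|f_t\|^2+h^{-2}\|f\|^2)$, so the last term here is at most $I$ for large $N_0$. Hence
\[
4\int\frac{\tau^3m^2}{\psi}f^2\le\|e^\phi\Box w\|^2+CI.
\]
Multiplying by $s\le1$ and using $4s\tau=\psi$ proves the lemma.
\end{proof}

\subsection{Almost monotonicity}
We now fix $\kappa=1/(8C_1)$.

\begin{lem}\label{lem_mono}
Let $w(s,t,y)$ be smooth, with $w(s)$ supported in $\Omega_s$, and let $E(s)=\int\beta e^{2\phi}w^2$. If $N_0$ is large enough, then
\[
E'(s)\le\|e^\phi\Box w\|^2+\|e^\phi(\p_s-\p_t^2)w\|^2,\qquad h\le s\le s_1.
\]
\end{lem}

\begin{proof}
Put $f=e^\phi w$ and $H=e^\phi(\p_s-\p_t^2)w$. Then
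\[
f_s=f_{tt}-2\phi_tf_t+(\phi_s+\phi_t^2-\phi_{tt})f+H.
\]
Integrating by parts in $t$, we find
\[
E'=-2\int\beta f_t^2+2\int\beta(\phi_s+\phi_t^2)f^2+\int(\beta_s+\beta_{tt}+2\beta_t\phi_t)f^2+2\int\beta fH.
\]
Here $\phi_t^2\le\tau^2$, $\phi_s=-2\tau^2+\tau\psi_s$, and $\psi_s=\kappa\ell^2/(sb)\le4\kappa\tau mb/\psi$. Thus
\[
\beta(\phi_s+\phi_t^2)\le-\beta\tau^2+4\kappa\tau^2m^2.
\]
Together with \eqref{eq_sizes}, this gives
\[
E'\le-2\int\beta(f_t^2+\tau^2f^2)+8\kappa\int\tau^2m^2f^2+\delta^{-C}h^{-1}\|f\|^2+\|H\|^2.
\]
By Lemma \ref{lem_carl} and the choice of $\kappa$, the second term is at most $\int\beta(f_t^2+\tau^2f^2)+\|e^\phi\Box w\|^2$. Since $\beta\tau^2\ge\delta^{C_\kappa}h^{-2}$, the third is at most $\int\beta\tau^2f^2$ for large $N_0$.
\end{proof}

\subsection{End of the proof}
Fix $N_0$. From now on constants may depend on $\kappa$ and $N_0$, which depend only on $n,\Lambda,r$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We apply Lemma \ref{lem_mono} to
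\[
w=\chi(4y_1/r)\,\chi(\psi/\eta)\,U.
\]
Since $\ell(h)=2\Lambda\ge R$, we have $E(h)=0$. By \eqref{eq_U}, both $\Box w$ and $(\p_s-\p_t^2)w$ are bounded by $\delta^{-C}(|U|+|dU|)$. They are supported in the union of
\[
\Sigma_1=\{y_1\ge r/4,\ \eta\le\psi\le2\eta\},\qquad \Sigma_2=\{r/4\le y_1\le r/2,\ \psi\ge\eta\}.
\]

On $\Sigma_1$ we have $2\phi\le\eta^2/h=\delta^2/(64s_1)$. By the spectral theorem, the $L^2$ norms of $U$ and $dU$ there are at most $Cs^{-1/2}$.

The set $\Sigma_2$ is contained in $\Sigma_2'=\{r/8\le y_1\le5r/8,\ \psi\ge\eta/2\}$. On $\Sigma_2'$, properties (i) and (ii) give $\Xi(y)\in B(p,r)$ and $0<\psi\le\vartheta$. Thus \eqref{eq_obs} bounds $e^\phi U$, $e^\phi U_t$ and $e^\phi U_{tt}$ in $L^2(\Sigma_2')$. Multiply $\Delta_gU=U_{tt}$ by $\tilde\chi^2e^{2\phi}U$, where $\tilde\chi$ is a cutoff equal to $1$ on $\Sigma_2$ and supported in $\Sigma_2'$, and integrate by parts. This gives
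\[
\|e^\phi\nabla_gU\|_{L^2(\Sigma_2)}\le\delta^{-C}\big(\|e^\phi U\|_{L^2(\Sigma_2')}+\|e^\phi U_{tt}\|_{L^2(\Sigma_2')}\big).
\]
Integrating the inequality of Lemma \ref{lem_mono} in $s$, we obtain
\[
E(s_1)\le e^{C/h}\cN^2+\delta^{-C}e^{\delta^2/(64s_1)}.
\]

Lift $B_0=B(x_0,c\delta)$, with $c$ small, to a neighborhood of $(L,0)$ in $Z$. Recall that $\rho(L,0)>\delta$ and $\ell(s_1)=\delta/4$. For $s=s_1$, we therefore have $\psi\ge\delta/2$ on $Q=\{|t|\le\delta/4\}\times B_0$. Hence $w=U$ and $2\phi\ge\delta^2/(16s_1)$ there. As $s_1\le\delta^3$, it follows that
\[
\|U(s_1)\|_{L^2(Q)}\le e^{C/h}\cN+\delta^{-C}e^{-c/\delta}.
\]
Let $s_*=2s_1$, so that $e^{-s_*P_g}v=\int G_{s_1}(t)U(s_1,t)\,dt$. Splitting this integral at $|t|=\delta/4$, we get
\begin{equation}\label{eq_local}
\|e^{-s_*P_g}v\|_{L^2(B_0)}\le e^{C/h}\cN+\delta^{-C}e^{-c/\delta}.
\end{equation}
The set $B(p,R-\delta)\setminus B(p,r)$ is covered by $C\delta^{-n}$ such balls $B_0$. On $B(p,R-\delta)\cap B(p,r)$, the bound \eqref{eq_local} follows directly from \eqref{eq_obs} with $t=0$, since $\vartheta\ge\delta$ there. Summing and recalling that $h=\delta^{N_0}$, we obtain \eqref{eq_uc} with $N=N_0+1$.

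Finally, $\|v-e^{-s_*P_g}v\|\le\delta\|v\|_{H^1}$. By volume comparison, $B(p,R)\setminus B(p,R-\delta)$ has volume at most $C\delta$. The embedding $H^1\subset L^{2n/(n-1)}$, which is uniform on $\cM(n,\Lambda)$, bounds the $L^2$ norm of $v$ on this set by $C\delta^{1/(2n)}\|v\|_{H^1}$. Replacing $\delta$ by $\delta^{2n+1}$ and increasing $N$ gives \eqref{eq_uc2}. \qed

\section{Proof of Theorem \ref{thm_sharp}}\label{sec_sharp}

We use the entropy method of Mandache \cite{Ma}, see also \cite{RS2}. Let $g_0$ be the flat metric on $\R^n/(100\mathbb Z)^n$, and let $p_0=50e_1$ and $\cO=B(p_0,1)$. For a large integer $k$, put
\[
r=\frac1{1000k},\qquad z_0=0,\qquad z_i=(2+i/k)e_1,\quad 1\le i\le k.
\]
Fix $\chi\in C_0^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. For each of the $2^k$ sets $I\subset\{0,\dots,k\}$ containing $0$, define
\[
g_I=\Big(1+r^4\sum_{i\in I}\chi\big((x-z_i)/r\big)\Big)^2g_0.
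\]
These metrics are uniformly bounded in $C^4$, so they lie in a fixed class $\cM(n,\Lambda)$. We take $r_0=1/(2\Lambda)$.

We first show that
\begin{equation}\label{eq_sep}
d_{GH}(g_I,g_J)\ge r^5/100,\qquad I\ne J.
\end{equation}
For four points with mutual distances $d_{ab}$, put
\[
q=d_{13}^2+d_{24}^2-d_{12}^2-d_{23}^2-d_{34}^2-d_{41}^2.
\]
In Euclidean space, $q\le0$. For $i\in I$, consider the square with vertices $z_i\pm4re_1$, $z_i\pm4re_2$, in the metric $g_I$. Its sides miss the bumps and have length $4\sqrt2\,r$. Opposite vertices are at distance at least $8r+r^5$. Indeed, a curve joining them either meets $B(z_i,r/2)$, and then has Euclidean length at least $r$ inside $B(z_i,r)$, or has total Euclidean length at least $\sqrt{65}\,r$. Hence $q\ge32r^6$.

If \eqref{eq_sep} fails, there is a correspondence between the two spaces with distortion at most $r^5/50$. It takes each such square to a quadruple of diameter at most $9r$ with $q>0$. Every point of this quadruple lies within $11r$ of some $z_j$ with $j\in J$, since otherwise its distances would be Euclidean. Apply this to the squares at $z_0$ and $z_i$, where $0\ne i\in I$. All distances differ from the flat ones by $O(r^4)$, so we find $j,j'\in J$ with
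\[
\big||z_j-z_{j'}|-(2+i/k)\big|\le25r<1/k.
\]
This forces $\{j,j'\}=\{0,i\}$. Thus $I\subset J$, and by symmetry $I=J$. This proves \eqref{eq_sep}.

We next count the possible data. Let $H_I(t,x,y)$ be the difference of the heat kernels of $g_I$ and $g_0$, extended by zero to $t\le0$, and let $\cO'=B(p_0,2)$. The two metrics are equal and flat on $B(p_0,3)$. The Gaussian upper bounds and the maximum principle in that ball show that $H_I$ is uniformly bounded on $(-\infty,1]\times\cO'\times\cO'$. With $c_I=1/\operatorname{vol}(g_I)-1/\operatorname{vol}(g_0)$, the uniform spectral gap then gives $|H_I-c_I|\le Ce^{-ct}$ on $[-1,\infty)\times\cO'\times\cO'$. Moreover, $2\p_tH_I=(\Delta_x+\Delta_y)H_I$ there. On functions of mean zero, the difference of the source--to--solution maps of $g_I$ and $g_0$ has the kernel
\[
K_I(x,y)=\frac1{\Gamma(\alpha)}\int_0^\infty\big(H_I(t,x,y)-c_I\big)\,t^{\alpha-1}\,dt.
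\]
The interior analyticity estimates for the Euclidean heat equation yield $|\p^\nu K_I|\le C^{|\nu|+1}|\nu|!$ on a fixed neighborhood of $\overline\cO\times\overline\cO$, uniformly in $k$ and $I$.

Cover $\overline\cO\times\overline\cO$ by a fixed number of small cubes. On each, $K_I$ is within $c\eps$ of its Taylor polynomial of degree $C|\log\eps|$. Rounding the $C|\log\eps|^{2n}$ coefficients, each to one of $\eps^{-C}$ values, divides the sets $I$ into at most $\exp(C|\log\eps|^{2n+1})$ classes. Any two metrics in the same class satisfy \eqref{eq_data}.

Define $\eps_k\in(0,1)$ by $|\log\eps_k|^{2n+1}=ck$, with $c$ so small that there are fewer than $2^k$ classes. Then two distinct sets $I,J$ lie in one class, and \eqref{eq_sep} gives $d_{GH}(g_I,g_J)\ge c|\log\eps_k|^{-5(2n+1)}$. \qed

\end{document}
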